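\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\baselinestretch}{1.1}
\def\proof{{\em Proof. }}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\G{{\cal G}}
\def\d{\delta}
\def\D{\Delta}
\def\e{\varepsilon}
\def\L{\Lambda}
\def\o{\omega}
\def\r{\varrho}

\begin{document}

\title{{\bf Entropy-driven demixing of hard spheres\\ with arbitrarily small non-additivity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\begin{quote}
\hrulefill

We consider the continuum Widom--Rowlinson gas with a molecular hard core: spheres of the same color keep distance $1$, and spheres of different colors keep distance $1+\D$. Phase separation has been known when the core is small compared with the repulsion between colors. We prove that it occurs at high activity for every $\D>0$ and every number of colors, in dimensions $2$, $3$, $8$ and $24$, and that no translation invariant mixed phase survives. We also show that in the ordinary hard-sphere gas at high activity the spheres percolate through arbitrarily narrow gaps; this was known in the plane. The proof rests on a local rearrangement which bridges a crack between two dense regions without removing any sphere, and on a bound for the number of such bridges.

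\hrulefill
\end{quote}}

\section{Introduction}

The Widom--Rowlinson gas \cite{WR} is the standard example of a continuum system in which a phase transition is caused by entropy alone. Particles of different colors exclude each other, particles of the same color do not interact, and at high activity one color takes over. This was proved by Ruelle \cite{Rue}, extended to soft repulsion by Lebowitz and Lieb \cite{LL}, and later recognized as a percolation phenomenon \cite{CCK,GH}.

Real molecules of the same kind also exclude each other. If this is taken into account one arrives at the symmetric mixture of \emph{non-additive hard spheres}, a basic model of liquid state theory whose demixing has been studied numerically for fifty years \cite{MS,Am}. The theorems of Bricmont, Kuroda and Lebowitz \cite{BKL} and of Georgii and H\"aggstr\"om \cite{GH} admit such a molecular core as long as it is small compared with the range of the repulsion between colors. Many particles then fit into one interaction range, and it is unlikely that a region of this size is empty. A core of comparable size changes the problem, since the particles must now be packed tightly before the colors feel each other. On the square lattice this regime was analyzed by Georgii and Zagrebnov \cite{GZ}, who used reflection positivity to obtain phases with both positional and color order. The recent continuum results \cite{DR,HJLP} concern saturated or box-dependent interactions and do not apply to it.

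The aim of this paper is to remove the restriction on the size of the core. We treat two models in $\R^d$, $d\in\{2,3,8,24\}$:
\begin{enumerate}
\item the Widom--Rowlinson gas with molecular hard core, where the two exclusion distances are arbitrarily close to each other;
\item the ordinary gas of hard spheres.
\end{enumerate}
In the first model we prove demixing at all large activities. The reason is that spheres which almost touch form an infinite cluster, and this is what we prove for the second model. The question of such percolation goes back to Bowen, Lyons, Radin and Winkler \cite{BLRW}. Aristoff \cite{Ar} obtained it for disks when gaps larger than one radius are allowed, and Magazinov \cite{Mag} for disks and arbitrarily small gaps. To our knowledge the three-dimensional case has remained open, as has demixing at small non-additivity in any dimension.

The difficulty is that high density by itself does not imply connectivity. A polycrystal with large grains separated by thin cracks is almost optimally packed. Moreover, the usual local surgery is not available, because deleting a single sphere costs a factor equal to the activity. Our main tool is a way of bridging a crack which only translates a bounded number of spheres, whatever material lies in the crack. Its cost does not depend on the activity. A large crack offers many places for a bridge, whereas a configuration has room for only few bridges that are indispensable; hence large cracks are unlikely. The last step is in the spirit of Burton and Keane \cite{BK}. With \cite{Mag} we share the idea of measuring the defect from close packing and of moving spheres instead of deleting them. The dimension enters only through a stability property of densest packings, which we derive from \cite{FT,Hal,Via,CKMRV}.

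Section \ref{results} contains the models and results. The proofs of the two theorems are given in Section \ref{sec:proof}, and the property of densest packings is verified in Section \ref{sec:H}.

\section{Models and results}\label{results}

\subsection{The Widom--Rowlinson gas with molecular hard core}

A \emph{packing} is a set $\o\subset\R^d$ whose points, called \emph{centers}, have mutual distance at least $1$. We write $|\o|$ for the number of centers, $B(x,r)$ for the open ball around $x$, and $\r_*$ for the maximal number of centers per unit volume. Thus $\r_*=2/\sqrt3$ for $d=2$ and $\r_*=\sqrt2$ for $d=3$. Upper and lower densities are taken along the balls $B(0,r)$, $r\to\infty$. For $t>0$, the \emph{$t$-clusters} of $\o$ are the connected components of the graph in which centers of distance at most $1+t$ are joined.

Let $q\ge2$ and $\D>0$. A configuration of the model is a packing in which each center carries a color from $\{1,\dots,q\}$, and centers of different color have distance larger than $1+\D$. In other words, each $\D$-cluster is monochromatic. The Gibbs distribution in a bounded region with activity $z>0$ is obtained from $q$ independent Poisson processes of intensity $z$ by conditioning on these constraints, including those imposed by the boundary condition. Let $\G(z)$ be the associated set of Gibbs measures \cite{GH}.

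\begin{thm}\label{th:mix}
Let $d\in\{2,3,8,24\}$, $q\ge2$, $\D>0$ and $0<\e<\r_*/2$. There exists $z_0<\infty$ such that the following hold for all $z\ge z_0$.

{\rm (i) }There are $q$ distinct `colored' phases $\mu_1,\dots,\mu_q\in\G(z)$, invariant under all Euclidean motions. Under $\mu_i$ there is almost surely a $\D$-cluster of color $i$ with lower density at least $\r_*-\e$, and the remaining colors together have upper density at most $\e$.

{\rm (ii) }There is no mixed phase: under every translation invariant $\mu\in\G(z)$, almost surely some $\D$-cluster has lower density at least $\r_*-\e$.
\end{thm}

For each $\D>0$ we therefore have the following picture.
\begin{center}
\setlength{\unitlength}{1cm}
\begin{picture}(9,1.3)(0,-0.5)
\put(0,0){\line(1,0){2}}
\put(2.5,-0.03){$\ldots$}
\put(3.5,0){\vector(1,0){5}}
\put(8.7,-0.1){$z$}
\put(0,-0.1){\line(0,1){0.2}}
\put(-0.1,-0.5){$0$}
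\put(4.2,-0.1){\line(0,1){0.2}}
\put(4.05,-0.5){$z_0$}
\put(0.3,0.25){\small 1 mixed}
\put(5,0.25){\small $q$ colored}
\end{picture}
\end{center}

\medskip\noindent
{\bf Remark \thethm\ } (1) For small $z$ the Gibbs measure is unique, by disagreement percolation \cite{GHM}. So a phase transition does occur. We do not know whether it takes place at a single activity.

\smallskip\noindent
(2) The condition $\D>0$ cannot be weakened. For $\D=0$ the colors are independent and uniformly distributed, given the positions.

\smallskip\noindent
(3) If each color is given its own activity, the densities in the phases $\mu_i$ define $q$ different tangents to the pressure at the symmetric point. For $z\ge z_0$ the transition across this point is thus of first order.

\smallskip\noindent
(4) We make no claim about crystalline order. The local order of positions is used in the proof, but their behavior on large scales is left open.

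\subsection{The hard-sphere gas}

For $q=1$ the parameter $\D$ disappears, and the Gibbs distributions are Poisson processes of intensity $z$ conditioned to form a packing together with the boundary condition.

\begin{thm}\label{th:hs}
Let $d\in\{2,3,8,24\}$ and $t,\e>0$. For all sufficiently large $z$, every Gibbs measure of the hard-sphere gas has an infinite $t$-cluster almost surely. If the measure is translation invariant, then almost surely some $t$-cluster has lower density at least $\r_*-\e$.
\end{thm}

\noindent
{\bf Remark \thethm\ } For $d=2$ the first assertion is the theorem of Magazinov \cite{Mag}. Our proof applies without change if a bounded pair potential of finite range is added to the hard core.

\subsection{The r\^ole of the dimension}

Let $\kappa>1/2$ and $\d>0$. We call a center $x\in\o$ \emph{caged} if for each unit vector $n$ there is some $x'\in\o$ with
\[
|x'-x|\le1+\d\quad\mbox{and}\quad (x'-x)\cdot n\ge\kappa\;.
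\]
Let $u(\o)$ be the number of centers that are not caged. Theorems \ref{th:mix} and \ref{th:hs} will be proved in every dimension $d\ge2$ in which the following condition holds.

\begin{itemize}
\item[(H)] There exists $\kappa>1/2$ such that for each $\d\in\;]0,1/10]$ there are $c,C>0$ with
\[
|\o|+c\,u(\o)\le \r_*\,s^d+C\,s^{d-1}
\]
for all packings $\o$ contained in a cube of side $s\ge1$.
\end{itemize}

\begin{prop}\label{prop:H}
Condition {\rm (H)} holds for $d=2,3,8$ and $24$.
\end{prop}

\noindent
{\bf Remark \thethm\ } (1) The other dimensions remain open, and (H) should not be expected in all of them. For $d=9$ the densest known packings include the `fluid diamond' packings of Conway and Sloane \cite{CS}, which consist of two interpenetrating lattices that need not touch each other.

\smallskip\noindent
(2) The constant $c$ is found by compactness, so that we obtain no numerical value for $z_0$.

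\section{Proof of Theorems \ref{th:mix} and \ref{th:hs}}\label{sec:proof}

We first state a contour estimate and deduce the theorems from it. Its proof occupies the remaining three subsections.

We assume (H) and fix $\d\in\;]0,1/10]$ such that $1/\d$ is an integer, $(1+\d)^2<2\kappa$, and $2\d\le\D$ resp.\ $2\d\le t$. Two centers are \emph{tight} if their distance is at most $1+\d$, and \emph{linked} if it is at most $1+2\d$. From now on the words \emph{connected} and \emph{cluster} refer to links, and a \emph{tight path} is a sequence of centers in which consecutive ones are tight. The letters $c,C$ stand for positive constants depending only on $d$ and $\d$.

\subsection{Seas of good boxes}

Consider the box $\L=[-L,L[^d$, and let $d\o$ be the Lebesgue--Poisson measure $\sum_k dx_1\cdots dx_k/k!$ on finite subsets of $\L$. For $Q\ge1$, a probability measure $\nu$ is called \emph{$(z,Q)$-regular} if
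\[
\nu(d\o)=\mbox{const}\cdot z^{|\o|}\,F(\o)\,1_{\{\o\cup\xi\mbox{\scriptsize\ is a packing}\}}\,d\o\;,
\]
where $\xi$ is a packing in $\L^c$ and $F$ is a positive function which changes by at most a factor $Q$ when one center is added.

Hard-sphere Gibbs distributions are $(z,1)$-regular. For the colored model, take the Gibbs distribution in a large cube $V$ with empty boundary condition and forget the colors. The resulting measure $\nu_V$ gives a packing the weight $z^{|\o|}q^{k(\o)}$, where $k(\o)$ is the number of $\D$-clusters; this is the continuum random-cluster model of \cite{CCK,GH} with a hard core. Only a bounded number of centers fit within distance $1+\D$ of a point, so adding a center changes $k$ by a bounded amount. Hence the conditional distributions of $\nu_V$ in translates of $\L$, given the positions outside, are $(z,Q)$-regular with $Q=Q(d,q,\D)$.

Given $\e>0$, we call $\L$ \emph{good} if $\o\cap\L$ has a cluster with at least $(\r_*-\e)|\L|$ centers, and \emph{bad} otherwise.

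\begin{prop}\label{contour}
Let $Q\ge1$ and $\e>0$. For each sufficiently large $L$ there exists $z_0$ such that $\nu(\L\mbox{ is bad})\le\e$ whenever $z\ge z_0$ and $\nu$ is $(z,Q)$-regular.
\end{prop}

Fix a small $\e$, and $L$ and $z$ as in the proposition. A site $v\in\Z^d$ is called good or bad according to the state of the box $\L+Lv$.

\begin{lem}\label{product}
Let $\mu$ be a hard-sphere Gibbs measure, or an element of $\G(z)$ invariant under $2L\Z^d$. Then for each finite $\Gamma\subset\Z^d$,
\[
\mu(\mbox{all sites of $\Gamma$ are bad})\le 2\,\e^{|\Gamma|/2^d}\;.
\]
\end{lem}
\proof Sites in the same class modulo $2$ have disjoint boxes, and one class contains at least $|\Gamma|/2^d$ sites of $\Gamma$. Successive conditioning thus gives the bound $p=\e^{|\Gamma|/2^d}$, both for hard spheres and for the measures $\nu_V$.

Now let $\mu\in\G(z)$ be periodic. A boundary condition for $V$ can only decrease the weight of a configuration, and it has no effect at distance larger than $1+\D$. The partition function with any boundary condition is therefore at least $e^{-o(|V|)}$ times that with empty boundary condition. Hence the law of the positions in $V$ under $\mu$ is at most $e^{o(|V|)}\nu_V$. Choose an even $m$ such that the sets $\Gamma+v$, $v\in m\Z^d$, are disjoint. Let $X_1,\dots,X_M$ be the indicators of being entirely bad for those of them whose boxes lie in $V$. A product of $k$ distinct $X_j$ has $\nu_V$-expectation at most $p^k$. By Jensen's inequality,
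\[
e^{M\mu(X_1)}\le e^{o(|V|)}\,\nu_V\Big(\prod_j\big(1+(e-1)X_j\big)\Big)\le e^{o(|V|)}(1+2p)^M\;.
\]
Since $M$ is of order $|V|$, we obtain $\mu(X_1)\le2p$. $\Box$

\medskip\noindent
{\em Proof of Theorems \ref{th:mix} and \ref{th:hs}. }Let $\mu$ be as in the lemma. Call two sites $*$adjacent if their sup-distance is $1$. There are at most $C^k$ $*$connected sets of size $k$ which contain or enclose a given site, and the exterior $*$boundary of such a set is connected \cite{Tim}. For small $\e$ the Peierls argument therefore shows that, almost surely, the good sites which are not enclosed by a $*$connected set of bad sites form an infinite connected set. We call it the \emph{sea}. It contains any given site with probability at least $1-C\e^{1/2^d}$.

The boxes of two adjacent sites overlap in half their volume. For large $L$, a half box contains at most $(\r_*+\e)|\L|/2$ centers. If both boxes are good, each of their large clusters thus has at least $(\r_*-3\e)|\L|/2$ centers in the overlap. For $\e<\r_*/7$ the two clusters must then meet. So the large clusters of all boxes of the sea belong to a single infinite cluster. This proves the first assertion of Theorem \ref{th:hs}.

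A translation invariant Gibbs measure is a mixture of Gibbs measures that are ergodic under $2L\Z^d$, and the above applies to each of them. By the ergodic theorem, used for the disjoint boxes with $v\in2\Z^d$, the infinite cluster has lower density at least $(1-C\e^{1/2^d})(\r_*-\e)$. As $\e$ is arbitrary, this completes the proof of Theorem \ref{th:hs} and gives Theorem \ref{th:mix}(ii).

For (i), the usual compactness and averaging argument provides some $\mu\in\G(z)$ which is invariant under Euclidean motions and permutations of colors. Let $A_i$ be the event that color $i$ has lower density larger than $\r_*/2$. These events are disjoint, tail measurable and invariant under Euclidean motions. By (ii) and symmetry each has probability $1/q$. The measures $\mu_i=\mu(\,\cdot\,|A_i)$ thus belong to $\G(z)$ and have the required properties. $\Box$

\subsection{Clean sites}

We now work inside $\L$, on a smaller scale. Put $a=6/\d$ and $b=da$. Let $I$ be the set of all $y\in a\Z^d$ with $B(y,6b)\subset\L$. This is a discrete cube with $n^d$ points, say, which from now on are called \emph{sites}. A center is \emph{near} $y$ if it lies in $B(y,b)$. The site $y$ is \emph{clean} if there is a center near $y$ and all centers in $B(y,5b)$ are caged.

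\begin{lem}\label{clean}
Let $y$ be clean, $x$ a center near $y$, and $w\in B(y,2b)$. Then there is a tight path in $B(y,5b)$ from $x$ to a center at distance less than $1$ from $w$.
\end{lem}
\proof If a caged center has distance $s\ge1$ from $w$, then one of its tight neighbors has squared distance at most $s^2-2\kappa s+(1+\d)^2$ from $w$. This is smaller than $s^2$ by at least $2\kappa-(1+\d)^2>0$. Starting from $x$ we can iterate this step, since we stay in $B(w,3b)\subset B(y,5b)$. $\Box$

\medskip
If $w$ is itself a center, the path ends at $w$. So the centers near a clean site $y$ are joined to each other, and to those near any adjacent site, by tight paths in $B(y,5b)$. In particular we can speak of the cluster of a clean site.

\begin{lem}\label{few}
There exists $K_0=K_0(d,\d)$ such that for each large $L$ the event
\[
{\cal D}=\big\{\,|\o|\ge\r_*|\L|-K_0n^{d-1},\mbox{ and at most $K_0n^{d-1}$ sites are unclean}\,\big\}
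\]
satisfies $\nu({\cal D})\to1$ as $z\to\infty$, uniformly over all $(z,Q)$-regular $\nu$.
\end{lem}
\proof By averaging over translates of a densest packing we see that the concentric cube of side $2L-6$ contains a packing with $N\ge\r_*(2L-6)^d$ centers. Dilate it by the factor $1+1/L$. Then each center can be moved freely by up to $1/(2L)$, whatever the boundary condition. Normalizing $F(\emptyset)=1$, we find that the configurations with $N$ centers have total weight at least $z^N$ times a positive constant depending on $L$ and $Q$. Those with fewer centers have weight $O(z^{N-1})$. Hence $\nu(|\o|\ge N)\to1$.

Now add a center at each site which has no center near it. The result is a packing in which the new centers are not caged and cage no old ones. Each uncaged center is responsible for at most $C$ unclean sites. So (H) shows that there are at most $CL^{d-1}$ unclean sites when $|\o|\ge N$. $\Box$

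\subsection{Bridging a crack}

The following deterministic lemma is the heart of the proof. A \emph{hole} is a point at distance larger than $1+\d$ from all centers.

\begin{lem}\label{bridge}
There exists $r_0=r_0(\d)$, and for each $r_1\ge r_0$ a finite set $T\subset\R^d$, with the following property. Let $\o$ be a finite packing, and $S\subset\o$ a connected set such that each point of $B(0,b)$ has distance less than $1$ from $S$. Let $P\subset\o$ be a tight path which is not connected to $S$ and whose distance $r$ from the origin lies in $[r_0,r_1]$. Then one can translate the centers in $B(0,2r_1)$ by vectors from $T$, keeping them in this ball and leaving $S$ fixed, so as to obtain a packing $\o'$ for which one of the following holds.

{\rm (a) }$\o'$ has a hole in $B(0,r_1)$.

{\rm (b) }$S$ and the image of $P$ lie in one cluster of $\o'$, but are not joined by a tight path.
\end{lem}
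\proof Fix a finite set of unit vectors which approximates every unit vector to within $\d/100$. We proceed in steps, each of which translates some centers by $\d e$, with $e$ from this set. At any time, the \emph{core} is the current cluster of $S$, and the other centers are called \emph{free}. Only free centers are moved. So the core can only grow, and a moving center never overlaps a center of the core. By the assumption on $S$, no free center lies in $B(0,b)$.

We will check that $P$ stays connected, and we stop as soon as it joins the core. Before this last step the core has distance larger than $1+2\d$ from all free centers, and afterwards these distances still exceed $1+\d$. Hence (b) holds if we ever stop in this way.

\smallskip
\emph{Stage 1: Clearing the ball.} Suppose there is a free center in $B(0,r)$. Let $x$ be one of minimal norm $s$, and translate it by $\d e$, where $e$ approximates $-x/s$. We claim that no overlap arises. Suppose that $|x+\d e-x'|<1$ for another center $x'$. Since $|x-x'|\ge1$, this implies
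\begin{equation}\label{block}
(x'-x)\cdot e>\d/2\quad\mbox{and}\quad|x'-x|<1+\d\;.
\end{equation}
So $x'$ is free, and the component of $x'-x$ in the direction $-x/s$ exceeds $\d/3$. As $s\ge b\ge6/\d$, we get
\[
|x'|^2<s^2-2s\d/3+4\le s^2\;,
\]
contrary to the choice of $x$. The step is therefore admissible. It decreases $|x|$ by at least $\d/2$. We repeat it as long as possible; each center is then moved at most $2r/\d$ times, and $P$ is not moved at all. Unless we have stopped, all centers in $B(0,r)$ now belong to the core.

Choose $x_0\in P$ with $|x_0|=r$, and let $e$ approximate $-x_0/r$. The point $w=x_0+3e$ satisfies $|w|\le r-2$. If $w$ is a hole, we have (a). Otherwise there is a center of the core within distance $1+\d$ of $w$. It then suffices to move $x_0$ to $w$ without breaking $P$.

\smallskip
\emph{Stage 2: Stretching the path.} Put
\[
m=3/\d\;,\qquad R_1=2+5(10m+5)/\d\;,\qquad r_0=(R_1+2)^2\;,
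\]
and consider the function
\[
\varphi(x)=(x-x_0)\cdot e-\frac\d4\,|x-x_0|\;,
\]
where $x_0$ denotes the initial position. Its superlevel sets are very wide cones opening towards the origin. In step $j=1,\dots,m$ we translate by $\d e$ all centers in
\[
A_j=\{x\mbox{ free}:\ \varphi(x)\ge-10(m-j),\ |x-x_0|\le R_1\}\;,
\]
the positions being the current ones.

The truncation at $R_1$ is never felt. Indeed, let $\varphi(x)\ge-10m$ and $R_1-2\le|x-x_0|\le R_1+2$. Then the component of $x-x_0$ in the direction $-x_0/r$ is at least $\d(R_1-2)/5-10m=5$. Hence
\[
|x|^2\le r^2-10r+(R_1+2)^2\le r^2-9r\le(r-4)^2\;.
\]
But free centers move by at most $3$ during this stage, and so have norm at least $r-3$. Thus $x$ is not a free center. It follows that
\begin{equation}\label{closed}
x\in A_j,\ \ x'\mbox{ free},\ \ |x'-x|\le2,\ \ \varphi(x')\ge-10(m-j)\quad\Longrightarrow\quad x'\in A_j\;.
\end{equation}

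No overlap arises in step $j$. For if $x\in A_j$ would overlap a resting center $x'$, then (\ref{block}) holds. So $x'$ is free and
\[
\varphi(x')-\varphi(x)\ge(x'-x)\cdot e-\frac\d4\,|x'-x|>0\;,
\]
and (\ref{closed}) gives $x'\in A_j$, a contradiction.

Next, let $x,x'$ be consecutive centers of $P$, and let $j$ be the first step in which only one of them moves, say $x$. Before this step they are tight, and $\varphi(x')<-10(m-j)$ by (\ref{closed}). Since $\varphi$ is $2$-Lipschitz, both have $\varphi<-10(m-j)+4$ after the step. As the threshold increases by $10$, neither of them moves again. Their distance therefore never exceeds $1+2\d$, and $P$ stays connected.

Finally, the center starting at $x_0$ has $\varphi\ge0$ throughout, so it moves in every step. After $m$ steps it would be at $w$. Hence $P$ joins the core in step $m$ or earlier.

All moves take place within $B(0,r+R_1+1)\subset B(0,2r_1)$, and each center is moved at most $2r_1/\d+m$ times. This determines the finite set $T$. $\Box$

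\medskip
The cost of such a rearrangement is independent of the activity.

\begin{lem}\label{cost}
Let $U\subset\L$ be a ball of radius $R$ at distance at least $2$ from $\L^c$, and $T\subset\R^d$ a finite set. There is a constant $C'=C'(d,\d,R,|T|,Q)$ such that the following hold for each $(z,Q)$-regular $\nu$.

{\rm (a) }Suppose each packing in an event $E$ can be turned into a packing in $E'$ by translating the centers in $U$ by vectors from $T$, within $U$. Then $\nu(E)\le C'\nu(E')$.

{\rm (b) }$\nu(\mbox{there is a hole in $U$})\le C'/z$.
\end{lem}
\proof Let $M$ bound the number of centers in a ball of radius $R+1$. For (a), fix the configuration outside $U$ and label the $k\le M$ centers in $U$. There are $|T|^k$ assignments of vectors to the labels. Each of them preserves Lebesgue measure and the particle number, and changes $F$ by at most a factor $Q^{2M}$. For (b), a new center can be inserted anywhere within distance $\d$ of a hole. Hence $z\,|B(0,\d)|\,Q^{-1}$ times the probability of a hole is at most the expected number of centers within distance $1$ of $U$, and so at most $M$. $\Box$

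\subsection{Contour estimate}

Let $u$ be $a$ times a coordinate unit vector. A \emph{line} is a maximal set of sites of the form $\{y+iu\}$; there are $n^{d-1}$ lines in the direction $u$. For integers $g<\ell$ we say that there is a \emph{$(g,\ell)$-crack} at $y$ if the points
\[
y+iu\quad(0\le i\le\ell)\qquad\mbox{and}\qquad y-iu\quad(g\le i\le\ell)
\]
are clean sites, and the clusters of $y$ and of $y-gu$ are different. Nothing is assumed about the region in between. Let $g_0$ be an integer with $g_0a\ge r_0+5b$.

\begin{lem}\label{cracks}
For each $g\ge g_0$ and $\eta>0$ there exists $\ell>g$ with the following property. If $L$ is large, $z$ is large depending on $L$, and $\nu$ is $(z,Q)$-regular, then
\[
\nu\big(1_{\cal D}\cdot\#\{\mbox{lines in direction $u$ with a $(g,\ell)$-crack}\}\big)\le\eta\,n^{d-1}\;.
\]
\end{lem}
\proof Put $r_1=ga+b$, choose an integer $h$ with $ha\ge2r_1+6b$, and let $\ell\ge6h$. For a site $y$ we write
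\[
U(y)=B(y,2r_1)\;,\qquad W(y)=B(y,ha+5b)\;,\qquad y^\pm=y\pm hu\;.
\]
We consider only sites with $W(y)\subset\L$. This misses the cracks on at most $O(n^{d-2})$ lines. Say that there is a \emph{bridge} at $y$ if
\begin{itemize}
\item[(B1)] the points $y\pm iu$, $h\le i\le\ell$, are clean sites;
\item[(B2)] the centers near $y^+$ and those near $y^-$ are connected within $W(y)$;
\item[(B3)] they are not connected in $\o\setminus U(y)$;
\item[(B4)] some site $y+iu$ with $|i|<h$ is unclean;
\item[(B5)] at most $2K_0n^{d-1}$ sites are unclean.
\end{itemize}

\emph{Step 1: Cracks can be turned into bridges.} Let $\o\in{\cal D}$ have a crack at $y$. We apply Lemma \ref{bridge} to $\o\cap W(y)$, with $y$ as the origin. Let $S$ be the set of centers joined by tight paths in $W(y)$ to those near $y$. By Lemma \ref{clean} it has the required covering property, and it contains the centers near $y^+$. The same lemma provides a tight path $P$ from a center near $y-gu$ to a center near $y^-$ which stays in the balls $B(y-iu,5b)$, $g\le i\le h$. Its distance from $y$ lies between $ga-5b\ge r_0$ and $r_1$.

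The rearrangement takes place in $U(y)$, and sites at distance at least $ha$ from $y$ keep their status. So (B1) and (B3) hold afterwards, and so does (B5) when $n$ is large. In case (b) of Lemma \ref{bridge} we also have (B2). Moreover (B4) holds, since otherwise Lemma \ref{clean} would give a tight path in $W(y)$ between $P$ and $S$. In case (a) there is a hole in $U(y)$. Lemma \ref{cost} thus yields
\begin{equation}\label{compare}
\nu({\cal D}\cap\{\mbox{crack at }y\})\le C_g\,\nu(\mbox{bridge at }y)+C_g/z\;,
\end{equation}
where $C_g$ does not depend on $\ell$, $L$ or $z$.

\smallskip
\emph{Step 2: There are few bridges.} Fix a configuration, put $s=2h+10d$, and let $Y$ be the set of all sites with a bridge in one residue class modulo $sa\Z^d$. Suppose that $Y\ne\emptyset$. The balls $W(y)$, $y\in Y$, are disjoint. Call a site \emph{covered} if its distance from $Y$ is less than $ha$. A \emph{grain} is a nearest-neighbor component of the set of clean uncovered sites. By Lemma \ref{clean}, all centers near the sites of one grain are connected by paths which avoid every $U(y)$, $y\in Y$.

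For $y\in Y$, none of the sites $y\pm iu$ with $h\le i\le\ell-2h$ is covered. Indeed, points of $Y$ on other lines are too far away. If such a site were covered by some $y'\in Y$ on the same line, then (B1) for $y$ would show that all sites $y'+ju$, $|j|<h$, are clean, contradicting (B4) for $y'$. Consequently, $y^+$ and $y^-$ belong to grains with at least $\ell/2$ sites. We call such grains large.

Form a graph whose vertices are the large grains, with one edge for each $y\in Y$, joining the grains of $y^+$ and $y^-$. This graph has no loops or cycles. For if the edge $y$ belonged to one, we could go around the other way, using the grains and property (B2) of the other edges. This would connect the centers near $y^+$ and $y^-$ outside $U(y)$, contrary to (B3). Hence the number of large grains exceeds $|Y|$.

In particular there are at least two large grains, so each of them has at least $\ell/2$ sites in its complement. By the isoperimetric inequality in the discrete cube $I$ \cite{BL}, each large grain has at least $c\,\ell^{(d-1)/d}\ge c\sqrt\ell$ boundary edges in $I$. Every such edge ends at an unclean or a covered site. In view of (B5),
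\[
c\sqrt\ell\;|Y|\le2d\,\big(2K_0n^{d-1}+(2h)^d|Y|\big)\;.
\]
If $\ell$ is large compared with $h$, this gives $|Y|\le Cn^{d-1}/\sqrt\ell$. So any configuration has at most $Cs^dn^{d-1}/\sqrt\ell$ bridges.

\smallskip
Summing (\ref{compare}) over $y$, we bound the expectation in the lemma by
\[
C_g\,Cs^d\,n^{d-1}/\sqrt\ell+C_g\,n^d/z+O(n^{d-2})\;.
\]
It remains to choose first $\ell$, then $L$, and finally $z$ sufficiently large. $\Box$

\medskip
The length $\ell$ has to be much larger than the width $g$ of the crack. Since a typical line meets only boundedly many unclean sites, we can arrange this by the pigeonhole principle.

\medskip\noindent
{\em Proof of Proposition \ref{contour}. }Let $\eta>0$ and let $K\ge K_0/\eta$ be an integer. Starting from $\ell_0=g_0$ we define, for $j=0,\dots,K+1$,
\[
g^{(j)}=(K+1)(\ell_j+1)\;,
\]
and let $\ell_{j+1}$ be the length which Lemma \ref{cracks} provides for $g^{(j)}$ and $\eta/(K+2)$. Call a line \emph{coherent} if it has at most $K$ unclean sites and no $(g^{(j)},\ell_{j+1})$-crack for any $j$. On ${\cal D}$, at most a fraction $\eta$ of the lines in a given direction have more than $K$ unclean sites. By Lemmas \ref{few} and \ref{cracks}, the expected fraction of incoherent lines in each direction is therefore at most $3\eta$, provided $L$ and then $z$ are large enough.

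On a coherent line the clean sites form at most $K+1$ runs. So there is some $j\le K+1$ for which no run has its length in $]\ell_j,\ell_{j+1}]$. Call a run long if it has more than $\ell_{j+1}$ sites. Two successive long runs are separated by fewer than $g^{(j)}$ sites. If their clusters were different, there would be a $(g^{(j)},\ell_{j+1})$-crack at the first site of the second run. Hence all long runs have the same cluster. They contain all sites of the line, apart from at most $g^{(K+1)}$ exceptions, a number independent of $L$.

Now choose two sites $y,y'$ independently and uniformly from $I$, and pass from $y$ to $y'$ by changing one coordinate at a time. The endpoints of each of these $d$ moves are independent uniform points on a uniformly chosen line. For large $L$, the probability that $y$ and $y'$ are clean and have the same cluster is thus at least $1-4d\eta$. Let $X$ be the largest fraction of sites which are clean and share one cluster. Given $\o$, the probability just considered is at most $X$. Hence $\nu(1-X)\le4d\eta$, and
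\[
\nu\big(X<1-\sqrt\eta\,\big)\le4d\sqrt\eta\;.
\]
Apart from $O(L^{d-1})$ centers close to $\L^c$, each center is near some site, and at most $C$ centers are near any one site. On ${\cal D}\cap\{X\ge1-\sqrt\eta\}$ there is therefore a cluster with at least $(\r_*-C\sqrt\eta)|\L|-O(L^{d-1})$ centers. The proposition follows by taking $\eta$ small. $\Box$

\section{Proof of Proposition \ref{prop:H}}\label{sec:H}

The following arrangements of unit vectors will occur: the regular hexagon for $d=2$, the twelve neighbors in the face-centered cubic or the hexagonal close packing for $d=3$, and the normalized minimal vectors of the $E_8$ and the Leech lattice. In each case every direction makes an angle of less than $60^\circ$ with some vector of the arrangement. For $d=2,3$ the largest angle is $30^\circ$ resp.\ $45^\circ$. For $d=8,24$ a direction without this property would allow us to add one more vector, whereas the kissing numbers $240$ and $196560$ are maximal \cite[Chapter 13]{SPLAG}. We fix $\kappa>1/2$ strictly below the cosine of the largest angle. For any $\d>0$, a center is then caged as soon as its neighbors are sufficiently close to one of these arrangements.

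It suffices to consider periodic packings that are \emph{saturated}, in that no center can be added. We will show that
\begin{equation}\label{per}
N+c\,u\le\r_*V
\end{equation}
for each such packing with a cubic period cell of volume $V$, where $N$ and $u$ count the centers and the uncaged centers per cell. To deduce (H), repeat the given packing with period $s+2$, and add centers periodically until it is saturated. Each new center increases $N$ by one and cages at most $C$ old centers. So (H) follows from (\ref{per}) after decreasing $c$.

\medskip\noindent
{\bf The case $d=2$. }Each Voronoi cell of a packing has area at least $1/\r_*$, with equality only for the regular hexagon circumscribed about the disk of diameter $1$ \cite{FT}. In saturated packings the cells are uniformly bounded, and their area depends continuously on the nearby centers. By compactness, the cell of an uncaged center has area at least $1/\r_*+c$. Summing over one period gives (\ref{per}).

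\medskip\noindent
{\bf The case $d=3$. }We use the following result of Hales \cite[Theorems 1.5--1.7]{Hal}, rescaled to diameter $1$. To each center $x$ of a saturated packing one can associate a `decomposition star' $D(x)$, which records the relative positions of the nearby centers together with some combinatorial data. The stars lie in a compact space, on which there is a continuous function $f$ with the following properties.
\begin{itemize}
\item If $v(x)$ is the volume of the Voronoi cell of $x$, then the sum of $f(D(x))-v(x)$ over the centers in a ball of radius $r\ge1$ is bounded above by a constant times $r^2$.
\item $f\ge1/\r_*$. Equality holds only if the centers within distance $1.255$ of $x$ form one of the two arrangements of twelve neighbors mentioned above.
\end{itemize}
(In the notation of \cite{Hal}, $f={\rm vol}\,\Omega+A_0$, which is a decreasing affine function of the score.) By compactness, $f(D(x))\ge1/\r_*+c$ whenever $x$ is not caged. Summing over a large ball and dividing by its volume we obtain (\ref{per}).

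\medskip\noindent
{\bf The cases $d=8$ and $d=24$. }Viazovska \cite{Via} and Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV} have constructed a radial Schwartz function $f$ with $f(0)=\r_*$, $\hat f(0)=1$, $\hat f\ge0$, and $f(x)\le0$ for $|x|\ge1$. For $|x|\ge1$ it vanishes only if $|x|$ is the length of a vector of the $E_8$ resp.\ Leech lattice, scaled to minimal distance $1$.

Put $\r=N/V$, and let $\hat\o(k)=\sum_xe^{2\pi ik\cdot x}$, where $x$ runs through the centers in one cell and $k$ through the dual of the period lattice. As in \cite{CE}, Poisson summation gives
\begin{equation}\label{poisson}
N(\r_*-\r)=\sum_x\ \sum_{x'\in\o\setminus\{x\}}|f(x-x')|+\frac1V\sum_{k\ne0}\hat f(k)\,|\hat\o(k)|^2\;.
\end{equation}
Choose a strictly positive Schwartz function $g$ of integral $1$ such that $\hat g$ is supported in a small ball on which $\hat f\ge1/2$. Write $G(w)=\sum_{x\in\o}g(w-x)$. By Parseval's identity, the last term in (\ref{poisson}) is at least half the integral of $(G-\r)^2$ over the cell. Since both $N(\r_*-\r)$ and $V(\r_*-\r)^2$ are at most $\r_*(\r_*V-N)$, we arrive at
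\begin{equation}\label{defect}
\sum_x\ \sum_{x'\in\o\setminus\{x\}}|f(x-x')|+\int_{\rm cell}(G-\r_*)^2\le C\,(\r_*V-N)\;.
\end{equation}

Consider now an arbitrary packing of $\R^d$ which contains the origin and satisfies $G\equiv\r_*$ and $f(x-x')=0$ for all $x\ne x'$. Rescale it by the factor $\sqrt2$ resp.\ $2$. It then has density $1$, and all squared distances are even integers. So it generates an even lattice. This lattice has density at least $1$ and is therefore unimodular. By Poisson summation and the small support of $\hat g$, the function $G$ of the lattice is the same constant as that of the packing. As $g>0$, the packing is the whole lattice. Hence it is $E_8$, resp.\ the even unimodular lattice of minimal norm $4$, which is the Leech lattice \cite{SPLAG}.

By compactness of the space of packings, it follows that there are $R$ and $c$ such that, in any packing, the pairs and points within distance $R$ of an uncaged center contribute at least $c$ to the expression on the left of (\ref{defect}). Each pair and each point is counted in this way for boundedly many centers. The left-hand side of (\ref{defect}) is thus at least a constant times $u$, which proves (\ref{per}). $\Box$

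\end{document}
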